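\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb,mathtools,hyperref,cleveref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qtn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbV}{\mathbb{V}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\al}{\alpha}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\Del}{\Delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\sig}{\sigma}
\newcommand{\Sig}{\Sigma}
\newcommand{\ze}{\zeta}
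\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\eu}{eu}
\newcommand{\bs}{\backslash}
\newcommand{\conj}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\title{An infinite family of quadrilateral groups\\ with a modular embedding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Stover found three commensurability classes of cocompact Fuchsian groups that have a modular embedding and are neither arithmetic nor commensurable with a triangle group. This paper shows that there are infinitely many. For every $m \ge 1$ there is such a group of signature $(0; 6m, 8m, 9m, 72m)$, and its adjoint trace field is $\bbQ(\cos(\pi/36m))$. The groups come from a general construction, based on a braid action on pairs of roots in a lattice, applied to $E_8$. A separate short argument extends Stover's theorem on totally geodesic curves from complex hyperbolic $2$-orbifolds to every dimension.
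\end{abstract}

\section{Introduction}\label{sec:Intro}

Let $\Gam < \PU(1,1)$ be a lattice, acting on the unit disk $\bbB^1$, and suppose that its \emph{adjoint trace field} $\bbQ(\Tr\Ad(\Gam))$ is a totally real number field. Each real embedding $\sig$ of this field gives a Galois conjugate representation $\gam \mapsto \gam^\sig$. As in \cite{Stover}, one says that $\Gam$ has a \emph{modular embedding} if, whenever $\Gam^\sig$ is unbounded, there is a holomorphic or antiholomorphic map $\phi^\sig : \bbB^1 \to \bbB^1$ with
\[ \phi^\sig \circ \gam = \gam^\sig \circ \phi^\sig \qquad (\gam \in \Gam). \]

Few sources of such groups are known. For arithmetic groups the condition is empty, and Cohen and Wolfart verified it for triangle groups \cite{CW}. Schmutz Schaller and Wolfart asked whether these are the only examples up to commensurability \cite[Prob.\ 1]{SSW}. Teichm\"uller curves give infinitely many others \cite{Calta, McMullenHilbert, Moller}, but they always have cusps. The cocompact case stayed open until Stover \cite{Stover} produced three groups, of signatures $(0;2,10,10,10)$, $(0;2,4,4,8)$, and $(0;2,3,3,4)$. These were studied further in \cite{Zuevsky}, and they appear to represent the only cocompact classes in the literature beyond arithmetic and triangle groups. The main result of this paper, proved in \Cref{sec:Family}, gives infinitely many.

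\begin{thm}\label{thm:Main}
There are infinitely many commensurability classes of cocompact nonarithmetic Fuchsian groups that have a modular embedding and are not commensurable with a triangle group. More precisely, for every integer $m \ge 1$ there is such a group $\Gam_m$ with signature
\[ (0;\, 6m,\, 8m,\, 9m,\, 72m) \]
and adjoint trace field $\bbQ(\cos(\pi/36m))$. It has index two in the group generated by reflections in the sides of a compact quadrilateral. The groups $\Gam_m$ are pairwise incommensurable.
\end{thm}

Generators for $\Gam_m$ are written down in Remark \ref{rem:Matrices}. By contrast, for several families of symmetric quadrilaterals a modular embedding forces arithmeticity \cite{SSW, Ricker}.

Stover's groups uniformize totally geodesic curves on the complex hyperbolic orbifolds of Deraux, Parker, and Paupert \cite{DPP}. A nonarithmetic complex hyperbolic $2$-orbifold carries only finitely many such curves \cite{BFMS, BU}, so an infinite family obtained in that way would require infinitely many classes of nonarithmetic lattices in $\PU(2,1)$. The construction used here needs no ambient ball quotient. Its input is a finite configuration of roots.

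Let $L$ be a positive definite integral lattice and $u$ an isometry of $L$. A \emph{root} is a vector $x \in L$ with $\ip{x}{x} = 2$, and $r_x(y) = y - \ip{x}{y}x$ is the associated reflection. Let $\calP$ be the set of ordered pairs of roots modulo the relations $(x,y) \sim \pm(u^j x, u^j y)$. The group $M = \langle s, t \mid t^2 \rangle$ acts on $\calP$ by
\[ s[x,y] = [y, -r_y x], \qquad t[x,y] = [y, -ux]. \]
An \emph{admissible set} for $(L,u)$ is a finite transitive $M$-set $S$ with an equivariant labeling $S \to \calP$ such that:
\begin{itemize}\itemsep0em
\item $t$ has no fixed point in $S$;
\item if $p \in S$ has label $[x,y]$, then either $\ip{x}{y} = 0$ and the $s$-cycle of $p$ has length two, or $\ip{x}{y} = -1$ and the $s$-cycle of $p$ has length three.
\end{itemize}

\begin{thm}\label{thm:Construction}
Let $S$ be an admissible set for $(L,u)$ and $[x,y]$ the label of one of its points. Let $v$ be the number of $s$-cycles of length three and $e_1, \dots, e_r$ the lengths of the cycles of $s^{-1}t$. Suppose that $N$ is a common multiple of the $e_j$ such that
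\begin{enumerate}\itemsep0em
\item[(i)] $vN > 2|S|$ and $N \ge 2e_j$ for all $j$;
\item[(ii)] neither $u$ nor $u r_x r_y$ has an eigenvalue $e^{2\pi i \al}$ with $|\al| \le 1/N$.
\end{enumerate}
Then there is a cocompact Fuchsian group with a modular embedding whose signature is $(g; N/e_1, \dots, N/e_r)$, where $2g - 2 + r = v/2$.
\end{thm}

The proof is in \Cref{sec:Construction}. An admissible set gives a deformation, depending on a parameter $q$, of a finite index subgroup of $\PSL_2(\bbZ)$. At $q = e^{2\pi i/N}$ every cusp has become a cone point. When $q$ is a root of unity the representation occurs in the cohomology of a family of branched covers of the sphere, and the period maps of this family supply the $\phi^\sig$. \Cref{thm:Main} comes from an admissible set with $30$ elements for the $E_8$ lattice.

Several ingredients are borrowed. The closest precedent is the work of Ghazouani and Pirio \cite{GP}, who use twisted periods on elliptic curves to deform the modular curves $Y_1(N)$ into hyperbolic cone surfaces; in their setting some cusps survive. The braid action on parabolic cohomology is developed in general by Dettweiler and Wewers \cite{DW}. The matrices and hermitian forms below are relatives of the Burau representation and its unitary structure \cite{Squier, McMullenBraid}. Covers with dihedral Galois group were used to build Teichm\"uller curves in \cite{EMMW}, and recognizing a uniformization by a degree count is familiar from \cite{Moller, BM}.

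\medskip

Stover obtains his modular embeddings from a theorem about all totally geodesic curves on complex hyperbolic $2$-orbifolds \cite[Thm.\ 1.2]{Stover}, and he suggests that a version may hold in higher dimensions. It does.

\begin{thm}\label{thm:Ball}
Let $n \ge 2$. If the finite-area orbifold $\Gam \bs \bbB^1$ admits a holomorphic totally geodesic immersion into a complex hyperbolic $n$-orbifold of finite volume, then $\Gam$ has a modular embedding.
\end{thm}

The proof, in \Cref{sec:Ball}, is short and independent of the rest of the paper. Like Stover's, it starts from the variation of Hodge structure of Baldi and Ullmo \cite{BU}. Deligne's semisimplicity theorem then takes the place of the classification of period domains for $\PU(2,1)$.

\section{Preliminaries}\label{sec:Prelims}

\subsubsection*{Euler numbers}

Let $\wt{G}$ be the universal cover of $\PU(1,1) \cong \PSL_2(\bbR)$, let $z$ generate its center, and let $\rot : \wt{G} \to \bbR$ be the translation number, normalized by $\rot(z) = 1$. This is a continuous class function with $\rot(g^n) = n\rot(g)$ and $\rot(gz) = \rot(g) + 1$. If the image of $g$ in $\PU(1,1)$ has eigenvalue ratio $e^{2\pi i\theta}$ with $\theta \in \bbR$, then $\rot(g) \equiv \pm\theta$ modulo $\bbZ$.

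Let $Y$ be a closed oriented surface with $r \ge 1$ points removed, and let $c_1, \dots, c_r$ be positively oriented loops around the punctures. Since $\pi_1(Y)$ is free, any $\rho : \pi_1(Y) \to \PU(1,1)$ has a lift $\wt{\rho}$ to $\wt{G}$. Set
\[ \eu(\rho) \coloneqq \sum_{j=1}^r \rot(\wt{\rho}(c_j)) \]
(compare \cite{BIW}). This is independent of the lift because $\sum c_j = 0$ in homology. By the properties of $\rot$, it varies continuously along paths of representations and is multiplied by the degree on passing to a finite cover of $Y$. If every $\rho(c_j)$ is trivial, then up to sign it is the Euler number of the associated flat circle bundle on the closed surface \cite{Milnor}.

\begin{lem}\label{lem:Modular}
Suppose that $\rho$ takes values in $\PSL_2(\bbZ)$ and that $\rho(c_j)$ is conjugate in $\PSL_2(\bbZ)$ to $\left(\begin{smallmatrix} 1 & w_j \\ 0 & 1 \end{smallmatrix}\right)$. Then $|\eu(\rho)| = \frac{1}{6}\left|\sum w_j\right|$.
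\end{lem}

\begin{proof}
The preimage of $\PSL_2(\bbZ)$ in $\wt{G}$ is the braid group on three strands. The lift $T$ of $\left(\begin{smallmatrix} 1 & 1 \\ 0 & 1 \end{smallmatrix}\right)$ with translation number zero is a standard generator, and the exponent sum homomorphism sends $T$ to $1$ and $z$ to $\pm 6$. Each $\wt{\rho}(c_j)$ is conjugate to some $T^{w_j} z^{n_j}$, which has translation number $n_j$. Taking exponent sums gives $\sum w_j \pm 6 \sum n_j = 0$.
\end{proof}

\begin{lem}\label{lem:Maximal}
Let $\calO$ be a closed oriented hyperbolic $2$-orbifold with at least one cone point, and let $\rho : \pi_1(\calO) \to \PU(1,1)$ satisfy $|\eu(\rho)| \ge -\chi(\calO)$, where $\eu$ is computed on the complement of the cone points. Then $\rho$ fixes no point of $\bbP^1$. Moreover, any $\rho$-equivariant holomorphic map $P$ from the universal cover of $\calO$ to one of the two $\PU(1,1)$-invariant disks $D \subset \bbP^1$ is a biholomorphism.
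\end{lem}

\begin{proof}
Choose a finite orbifold cover of $\calO$ by a closed Riemann surface $\Sig$. The Euler number of $\rho$ on $\Sig$ has absolute value at least $-\chi(\Sig) > 0$. A subgroup of $\PU(1,1)$ fixing a point of $\bbP^1$ fixes a point of the closed unit disk, which forces the Euler number to vanish. This proves the first claim and shows that $P$ is not constant.

The bundle $P^*TD$ descends to a line bundle on $\Sig$ whose degree is, up to sign, the Euler number. The degree is nonpositive because the Poincar\'e metric has negative curvature. It also equals $\chi(\Sig) + b$, where $b \ge 0$ is the number of zeros of $dP$ on $\Sig$. Thus $-\chi(\Sig) - b \ge -\chi(\Sig)$, and $b = 0$. The Poincar\'e metric therefore pulls back to a Riemannian metric, which is complete since $\Sig$ is compact. Hence $P$ is a covering map onto $D$, and so a biholomorphism.
\end{proof}

\subsubsection*{The four-punctured sphere}

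Let $Z$ be an oriented sphere with punctures labeled $0, 1, 2, \infty$, so that
\[ \pi_1(Z) = \langle \gam_0, \gam_1, \gam_2, \gam_\infty \mid \gam_0\gam_1\gam_2\gam_\infty \rangle. \]
A representation of $\pi_1(Z)$ is recorded by the images $(g_0, g_1, g_2)$ of $\gam_0, \gam_1, \gam_2$. The mapping class group acts on conjugacy classes of representations by pushforward. Let $s$ and $t$ be the mapping classes that act by
\begin{equation}\label{eq:Moves}
s(g_0,g_1,g_2) = (g_0,\, g_2,\, g_2^{-1} g_1 g_2), \qquad t(g_0,g_1,g_2) = (g_0,\, g_2,\, g_0 g_1 g_0^{-1}).
\end{equation}
Then $t^2$ is conjugation by $g_0$, so it is trivial as a mapping class. The class $s$ is a half twist about the curve $\gam_1\gam_2$. The class
\[ d \coloneqq s^{-1}t \]
fixes $g_0$ and $g_2$ and conjugates $g_1$ by $g_2 g_0$, so it is a Dehn twist about $\gam_2\gam_0$. These two curves meet twice.

The Teichm\"uller space $\calT$ of $Z$ is the upper half-plane. The mapping class group is $\PSL_2(\bbZ) \ltimes (\bbZ/2)^2$, where $(\bbZ/2)^2$ acts trivially on $\calT$ and freely on the punctures \cite[\S 2.2.5]{FM}. Since $s$ and $t$ fix the puncture $0$, the group they generate acts faithfully on $\calT$. In suitable coordinates $s^{\pm 1} = \left(\begin{smallmatrix} 1 & 1 \\ 0 & 1 \end{smallmatrix}\right)$ and $d^{\pm 1} = \left(\begin{smallmatrix} 1 & 0 \\ -2 & 1 \end{smallmatrix}\right)$, so this group is $\Gam_0(2)/\{\pm 1\}$. It has presentation $\langle s, t \mid t^2 \rangle$ and will be identified with $M$. The orbifold $M \bs \calT$ has Euler characteristic $-1/2$, one cone point of order two, and two cusps, whose stabilizers are generated by $s$ and $d$.

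\subsubsection*{Parabolic cohomology and period maps}

Let $V$ be a complex vector space with a positive definite hermitian form, and let $\eta : \pi_1(Z) \to \U(V)$ have finite image $G_\eta$. The \emph{parabolic cohomology} $H(\eta)$ consists of the classes in $H^1(\pi_1(Z), V)$ that restrict to zero on each $\langle \gam_j \rangle$. If $C$ is the closed surface obtained by filling in the punctures of the $G_\eta$-cover of $Z$, then
\[ H(\eta) = \left(H^1(C, \bbC) \otimes V\right)^{G_\eta}. \]
The form $i\int \omega \wedge \conj{\omega'}$ on $H^1(C,\bbC)$ and the form on $V$ give a hermitian form on $H(\eta)$, called the \emph{Hodge form}.

A point $\tau \in \calT$ gives $C$ a $G_\eta$-invariant complex structure, hence a splitting $H(\eta) = H^{1,0}_\tau \oplus H^{0,1}_\tau$. By the classical theory of periods of Riemann surfaces, the summands are orthogonal, the Hodge form is positive definite on the first and negative definite on the second, and $H^{1,0}_\tau$ depends holomorphically on $\tau$. These structures are natural. If $f \in M$ and a unitary map identifies $f \cdot \eta$ with $\eta'$, then the induced isomorphism $H(\eta) \to H(\eta')$ is an isometry taking $H^{1,0}_\tau$ to $H^{1,0}_{f\tau}$. See \cite{DW, McMullenBraid} for more on these constructions.

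\section{The proof of \Cref{thm:Construction}}\label{sec:Construction}

Assume the hypotheses of \Cref{thm:Construction}. Let $p_0 \in S$ be the point chosen there and $M_0 < M$ its stabilizer. Since $t$ has no fixed point in $S$, the group $M_0$ is torsion-free, and $Y^\circ \coloneqq M_0 \bs \calT$ is a Riemann surface of Euler characteristic $-|S|/2$. Its punctures correspond to the cycles of $s$ and of $d$ on $S$.

Let $Y$ be obtained from $Y^\circ$ by filling in the punctures that correspond to $s$-cycles. There are $v + (|S| - 3v)/2$ of these, so $\chi(Y) = -v/2$. Let $\calO$ be the closed orbifold obtained from $Y$ by placing a cone point of order $N/e_j$ at the puncture of the $j$th $d$-cycle. Then
\begin{equation}\label{eq:Chi}
-\chi(\calO) = \frac{v}{2} - \frac{|S|}{N} > 0,
\end{equation}
so $\calO$ is hyperbolic and has the signature in the theorem. The goal is to show that its uniformizing group has a modular embedding.

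For $p \in S$ with label $[x,y]$ write $k(p) = \ip{x}{y}$, and for $q \in \bbC^*$ put
\[ A(p) \coloneqq \begin{pmatrix} 0 & 1 \\ -1 & k(p) \end{pmatrix}, \qquad B \coloneqq \begin{pmatrix} 0 & 1 \\ -q & 0 \end{pmatrix}. \]
Since $B^2$ is scalar, there is a unique map $\kappa_q : M \times S \to \PGL_2(\bbC)$ with
\[ \kappa_q(s,p) = A(p), \qquad \kappa_q(t,p) = B, \qquad \kappa_q(f'f, p) = \kappa_q(f', fp)\,\kappa_q(f,p). \]
Then $\rho_q(f) \coloneqq \kappa_q(f, p_0)$ is a representation of $M_0 = \pi_1(Y^\circ)$ with values in $\PGL_2(\bbZ[q^{\pm 1}])$.

\begin{lem}\label{lem:Local}
The representation $\rho_q$ factors through $\pi_1(Y)$, and a loop $c_j$ around the $j$th puncture of $Y$ has eigenvalue ratio $q^{\pm e_j}$. If $q$ is a primitive $N$th root of unity, then $\rho_q$ factors through $\pi_1(\calO)$. Finally, $|\eu(\rho_1)| = v/2$.
\end{lem}

\begin{proof}
The function $k$ is constant on $s$-cycles. One has $A(p)^2 = -1$ if $k(p) = 0$ and $A(p)^3 = 1$ if $k(p) = -1$, so loops around the filled punctures act trivially. Next,
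\[ \kappa_q(d,p) = A(dp)^{-1} B = \begin{pmatrix} q & k(dp) \\ 0 & 1 \end{pmatrix}. \]
The product of these matrices around the $j$th $d$-cycle is upper triangular with diagonal $(q^{e_j}, 1)$. It is conjugate, by a value of $\kappa_q$, to $\rho_q(c_j)^{\pm 1}$, with a sign that does not depend on $j$. If $q$ is a primitive $N$th root of unity, then $q^{e_j} \neq 1$, so this product is diagonalizable and has order $N/e_j$.

When $q = 1$, all values of $\kappa_q$ lie in $\PSL_2(\bbZ)$, and the product is $\left(\begin{smallmatrix} 1 & w_j \\ 0 & 1 \end{smallmatrix}\right)$ with $w_j$ the sum of $k$ over the cycle. Since $\sum w_j = -3v$, Lemma \ref{lem:Modular} gives the last claim.
\end{proof}

The next lemma shows that $\rho_q$ preserves a hermitian form when $|q| = 1$. With $[x,y]$ the label of $p_0$, define
\[ F(q) \coloneqq \frac{\det(1 - q\, u r_x r_y)}{\det(1 - qu)}. \]

\begin{lem}\label{lem:Form}
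Suppose that $|q| = 1$ and that the numerator and denominator of $F(q)$ are nonzero. Then $F(q)$ is real, and the matrix products defining $\rho_q$ preserve a nondegenerate hermitian form $h_q$ that depends continuously on $q$. This form is indefinite if and only if $F(q) > 0$. Also, $F(1) > 0$.
\end{lem}

\begin{proof}
Extend $\ip{\cdot}{\cdot}$ bilinearly to $L \otimes \bbC$, and for $x, y \in L$ put
\[ \beta(x,y) \coloneqq \ip{x}{(1 - qu)^{-1} y}. \]
This pairing is $u$-invariant. The identities $(1-g)^{-1} + (1-g^{-1})^{-1} = 1$ and $(1-g)^{-1}g = (1-g)^{-1} - 1$ for $g = qu$ give
\begin{equation}\label{eq:Beta}
\beta(x,y) + \conj{\beta(y,x)} = \ip{x}{y}, \qquad q\,\beta(y, ux) = \beta(y,x) - \ip{x}{y}.
\end{equation}
For $p \in S$ with label $[x,y]$ and $k = k(p)$, the matrix
\[ J(p) \coloneqq \begin{pmatrix} \beta(x,x) - 1 & \beta(x,y) \\ \beta(y,x) - k & \beta(y,y) - 1 \end{pmatrix} \]
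is therefore well defined and skew-hermitian.

Write $J = J(p)$ and $x' = ky - x = -r_y x$. The $(1,1)$, $(1,2)$, and $(2,2)$ entries of $A(p) J A(p)^*$ are
\[ J_{22}, \qquad kJ_{22} - J_{21} = \beta(y, x'), \qquad J_{11} - kJ_{12} - kJ_{21} + k^2 J_{22} = \beta(x',x') - 1. \]
By \eqref{eq:Beta}, those of $BJB^*$ are $J_{22}$, $-q^{-1}J_{21} = \beta(y,-ux)$, and $J_{11}$. Hence
\[ J(sp) = A(p) J(p) A(p)^*, \qquad J(tp) = B J(p) B^*. \]

To compute the determinant, let $X : \bbC^2 \to L \otimes \bbC$ have columns $x, y$, let $X^\top$ be its transpose with respect to $\ip{\cdot}{\cdot}$, and let $Q = \left(\begin{smallmatrix} 1 & k \\ 0 & 1 \end{smallmatrix}\right)$. Then $r_x r_y = 1 - X Q^{-1} X^\top$, so
\[ \frac{\det(1 - g r_x r_y)}{\det(1 - g)} = \det\!\left(Q + X^\top (1-g)^{-1} g X\right) = \det J(p). \]
Thus $h_q \coloneqq (iJ(p_0))^{-1}$ is an invariant hermitian form of determinant $-1/F(q)$. At $q = 1$ the matrix $J(p_0)$ is real and skew-symmetric, and it is invertible by (ii), so its determinant is positive.
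\end{proof}

From now on let $q_0 \coloneqq e^{2\pi i/N}$.

\begin{lem}\label{lem:Euler}
The form $h_{q_0}$ is indefinite, and $|\eu(\rho_{q_0})| \ge -\chi(\calO)$.
\end{lem}

\begin{proof}
Let $q = e^{2\pi i\al}$ with $0 \le \al \le 1/N$. By (ii), Lemma \ref{lem:Form} applies along this whole arc. Since $F(1) > 0$, the form $h_q$ is indefinite throughout. Conjugating the forms continuously to the standard one makes $\rho_q$ a path of representations $\pi_1(Y) \to \PU(1,1)$. Lift it to a path $\wt{\rho}_q$ and set
\[ \theta_j(\al) \coloneqq \rot(\wt{\rho}_q(c_j)) - \rot(\wt{\rho}_1(c_j)). \]
This function is continuous and vanishes at $0$, and $\theta_j(\al) \equiv \pm e_j\al$ modulo $\bbZ$ by Lemma \ref{lem:Local}. For $\al < 1/N$ one has $e_j\al < 1/2$, so $\theta_j$ does not reach $\pm 1/2$. Hence $|\theta_j(\al)| = e_j\al$, and by continuity this also holds at $\al = 1/N$. Therefore
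\[ |\eu(\rho_{q_0})| \ge |\eu(\rho_1)| - \sum_j \frac{e_j}{N} = \frac{v}{2} - \frac{|S|}{N}, \]
which is $-\chi(\calO)$ by \eqref{eq:Chi}.
\end{proof}

The remaining step is to realize $\rho_q$ in cohomology.

\begin{prop}\label{prop:Period}
Let $q$ be any primitive $N$th root of unity. Then $\rho_q$ fixes no point of $\bbP^1$. If $F(q) < 0$, then its image is bounded. If $F(q) > 0$, then its image is unbounded and preserves a round disk $D_q \subset \bbP^1$, and there is a $\rho_q$-equivariant holomorphic map $P_q : \wt{\calO} \to D_q$ from the universal cover of $\calO$.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:Maximal} and \ref{lem:Euler}, $\rho_{q_0}$ has no fixed point in $\bbP^1$, so neither does its Galois conjugate $\rho_q$. The numerator and denominator of $F$ are integer polynomials that do not vanish at $q_0$, so they do not vanish at $q$. If $F(q) < 0$, then $h_q$ is definite and the image is bounded. Suppose that $F(q) > 0$. Then $\rho_q$ is conjugate into $\PU(1,1)$, and it is unbounded because it has no fixed point.

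Let $V = L \otimes \bbC$. For a pair $(x,y)$ representing the label of $p \in S$, let $\eta_{x,y}$ be the unitary representation of $\pi_1(Z)$ on $V$ given by
\[ (g_0, g_1, g_2) = (qu,\, r_x,\, r_y). \]
Its image is finite because $\Aut(L)$ is finite. The moves \eqref{eq:Moves} take $\eta_{x,y}$ to $\eta_{y, -r_y x}$ and $\eta_{y,-ux}$, and they preserve the conjugacy class of $g_0 g_1 g_2$. Thus for every $p$, neither $\gam_0$ nor $\gam_\infty$ acts with eigenvalue $1$.

It follows that each class in $H^1(\pi_1(Z), V)$ contains a unique cocycle $\xi$ with $\xi(\gam_0) = 0$, and that the class is parabolic exactly when
\[ \xi(\gam_1) = ax, \qquad \xi(\gam_2) = by \]
for some $a, b \in \bbC$. The coordinates $(a,b)$ identify $H(\eta_{x,y})$ with $\bbC^2$. The unitary map $\pm u^j$ identifies $\eta_{x,y}$ with the representation of the equivalent pair $\pm(u^jx, u^jy)$, and it induces the identity in these coordinates.

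To find the effect of $s$ and $t$, regard $\xi$ as a lift of $\eta_{x,y}$ to the affine group of $V$, and apply \eqref{eq:Moves} to the lift. In this lift $\gam_0$ acts by the linear map $qu$, while $\gam_1$ and $\gam_2$ act by reflections in the affine hyperplanes
\[ \{w : \ip{x}{w} = a\} \qquad \text{and} \qquad \{w : \ip{y}{w} = b\}. \]
The image of the first hyperplane under the second reflection has equation $\ip{-r_y x}{w} = k(p)b - a$. Its image under $qu$ has equation $\ip{-ux}{w} = -qa$. So $s$ and $t$ act by
\[ (a,b) \longmapsto (b,\, k(p)b - a), \qquad (a,b) \longmapsto (b,\, -qa), \]
that is, by $A(p)$ and $B$.

Consequently, on the parabolic cohomology attached to $p_0$, the matrix product defining $\rho_q(f)$ preserves the Hodge form and takes $H^{1,0}_\tau$ to $H^{1,0}_{f\tau}$. By Schur's lemma the Hodge form is a nonzero real multiple of $h_q$, so it has signature $(1,1)$. Hence $H^{1,0}_\tau$ is a line, and $\tau \mapsto H^{1,0}_\tau$ is a $\rho_q$-equivariant holomorphic map from $\calT$ to the disk $D_q$ of positive lines.

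By Lemma \ref{lem:Local}, this map descends to the quotient of $\calT$ by the kernel of $M_0 \to \pi_1(\calO)$. That quotient is the complement in $\wt{\calO}$ of the discrete set lying over the punctures of $Y^\circ$. A holomorphic map to a disk extends over isolated points, and the extension still takes values in the open disk by the maximum principle. The extension is $P_q$.
\end{proof}

\begin{proof}[Proof of \Cref{thm:Construction}]
By Lemmas \ref{lem:Maximal} and \ref{lem:Euler}, the map $P_{q_0} : \wt{\calO} \to D_{q_0}$ is a biholomorphism. Thus $\rho_{q_0}$ is faithful on $\pi_1(\calO)$, and its image $\Gam$ is a cocompact Fuchsian group with $\Gam \bs D_{q_0} \cong \calO$. Its adjoint traces are real and lie in $\bbQ(q_0)$, so its adjoint trace field is contained in the totally real field $\bbQ(\cos(2\pi/N))$.

Any embedding $\sig$ of the adjoint trace field is the restriction of an automorphism $q_0 \mapsto q$ of $\bbQ(q_0)$, and then $\rho_{q_0}(f)^\sig = \rho_q(f)$. If $\Gam^\sig$ is unbounded, Proposition \ref{prop:Period} provides $P_q$, and
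\[ \phi^\sig \coloneqq P_q \circ P_{q_0}^{-1} : D_{q_0} \longrightarrow D_q \]
is a holomorphic map with the required equivariance.
\end{proof}

The proof also gives the following.

\begin{cor}\label{cor:Conjugates}
The adjoint trace field of $\Gam$ lies in $\bbQ(\cos(2\pi/N))$. The Galois conjugate of $\Gam$ induced by $q_0 \mapsto q$ is unbounded if and only if $F(q) > 0$.
\end{cor}

\section{The proof of \Cref{thm:Main}}\label{sec:Family}

Let $\ze$ be a primitive $15$th root of unity, let $L = \bbZ[\ze]$, and let $u$ be multiplication by $\ze$. Define an even function $j \mapsto \lam_j$ on $\bbZ/15$ by
\[ (\lam_0, \lam_1, \dots, \lam_7) = (2,\, 1,\, 0,\, -1,\, -1,\, -1,\, 0,\, 1). \]
Its sum over any coset of $3\bbZ/15$ or of $5\bbZ/15$ is zero, so $\sum_j \lam_j \omega^j = 0$ when $\omega$ is an imprimitive $15$th root of unity. At $\omega = e^{2\pi i k/15}$ with $k = \pm 1, \pm 2, \pm 4, \pm 7$, the sum is approximately $2.46$, $9.74$, $1.68$, $1.11$. So $\delta \coloneqq \frac{1}{15}\sum_j \lam_j \ze^j$ is totally positive, and
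\[ \ip{x}{y} \coloneqq \Tr_{\bbQ(\ze)/\bbQ}(\delta x \conj{y}) \]
is a positive definite $u$-invariant form on $L$. By Fourier inversion,
\[ \ip{\ze^i}{\ze^j} = \lam_{i-j}, \]
so the form is integral. In fact $L$ is the $E_8$ lattice and $-u$ is a Coxeter element, but this will not be needed.

\begin{prop}\label{prop:E8}
There is an admissible set $S$ for $(L,u)$ with $|S| = 30$ and $v = 4$ on which $d$ has four cycles, of lengths $1$, $8$, $9$, and $12$. One of its points has label $[1, \ze - 1]$.
\end{prop}

\begin{proof}
Consider the four triples
\begin{align*}
T_1 &= (1,\ \ze - 1,\ -\ze), & T_3 &= (1 + \ze^3,\ \ze^5,\ -1 - \ze^3 - \ze^5), \\
T_2 &= (1,\ \ze^3,\ -1 - \ze^3), & T_4 &= (1,\ \ze^2 + \ze^5,\ -1 - \ze^2 - \ze^5).
\end{align*}
All entries are roots, because $\lam_1 = 1$, $\lam_2 = 0$, and $\lam_3 = \lam_5 = -1$. Each triple has sum zero, so any two of its entries have inner product $-1$. If $T_i = (x_1, x_2, x_3)$, call the pairs
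\[ ia = (x_1,x_2), \qquad ib = (x_2,x_3), \qquad ic = (x_3,x_1) \]
its \emph{sides}. The operation $(x,y) \mapsto (y, -r_y x)$ permutes them by $ia \mapsto ib \mapsto ic \mapsto ia$. Denote this permutation of the twelve sides by $s$.

Each side $\ep = (x,y)$ has a \emph{length} $\ell = \ell(\ep)$ and a \emph{partner} side $\ep^* \neq \ep$ such that
\begin{equation}\label{eq:Side}
\big(\ip{\ze^j x}{y}\big)_{j = 0}^{\ell} = (-1, 0, \dots, 0, 1), \qquad \ep^* \sim (y, -\ze^\ell x).
\end{equation}
\Cref{tb:Sides} verifies this for six of the sides. Its last two rows use the relation $\ze^7 + \ze^{10} + \ze^{12} = -1 - \ze^2 - \ze^5$. The other six sides are the partners of these. They satisfy \eqref{eq:Side} with $\ell(\ep^*) = \ell(\ep)$ and $\ep^{**} = \ep$, because $\ip{\ze^j y}{-\ze^\ell x} = -\ip{\ze^{\ell - j}x}{y}$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|c|}
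\hline
$\ep$ & $\ip{\ze^j x}{y}$ & $\ell$ & $\ep^*$ & $(y, -\ze^\ell x)$ \\
\hline
$1a$ & $\lam_{j-1} - \lam_j$ & $1$ & $1b$ & $\ep^*$ \\
$1c$ & $-\lam_{j+1}$ & $2$ & $2a$ & $\ep^*$ \\
$2b$ & $-\lam_j - \lam_{j+3}$ & $2$ & $3a$ & $-\ep^*$ \\
$2c$ & $-\lam_j - \lam_{j+3}$ & $2$ & $4a$ & $\ep^*$ \\
$3b$ & $-\lam_j - \lam_{j+2} - \lam_{j+5}$ & $3$ & $4c$ & $-\ze^8\ep^*$ \\
$3c$ & $-\lam_{j-3} - 2\lam_j - \lam_{j+2} - \lam_{j+3} - \lam_{j+5}$ & $5$ & $4b$ & $\ze^{-2}\ep^*$ \\
\hline
\end{tabular}
\caption{Lengths and partners of the sides $\ep = (x,y)$}\label{tb:Sides}
\end{table}

Let $S$ be the set of pairs $(\ep, j)$ with $\ep$ a side and $0 \le j < \ell(\ep)$. It has $2(1+2+2+2+3+5) = 30$ elements. Writing $\ell = \ell(\ep)$, define
\[ t(\ep, j) = (\ep^*, \ell - 1 - j), \qquad s(\ep, j) = \begin{cases} (s\ep, 0) & j = 0, \\ (\ep^*, \ell - j) & j > 0. \end{cases} \]
For $\ep = (x,y)$, give $(\ep, j)$ the label $[\ze^j x, y]$. This labeling is equivariant. Indeed,
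\[ t[\ze^j x, y] = [y, -\ze^{j+1}x] = [\ze^{\ell - 1 - j}y, -\ze^\ell x], \]
and for $j > 0$ the roots $\ze^j x$ and $y$ are orthogonal, so
\[ s[\ze^j x, y] = [y, -\ze^j x] = [\ze^{\ell - j}y, -\ze^\ell x]. \]
The involution $t$ has no fixed point. The points with $j = 0$ form four $s$-cycles of length three and have inner product $-1$. The others form $s$-cycles of length two and have inner product $0$.

Finally, $d$ sends $(\ep, j)$ to $(\ep, j+1)$ if $j < \ell - 1$, and it sends $(\ep, \ell - 1)$ to $(s^{-1}(\ep^*), 0)$. Its cycles therefore run through the sides
\[ (1a), \qquad (3b, 4b), \qquad (2b, 3c, 4a), \qquad (1b, 1c, 2c, 4c, 3a, 2a), \]
and have lengths $1$, $3 + 5$, $2 + 5 + 2$, and $1 + 2 + 2 + 3 + 2 + 2$. The last cycle meets all four triples, so $M$ acts transitively.
\end{proof}

Take $p_0 = (1a, 0)$, and let
\[ \Phi(q) = 1 - q + q^3 - q^4 + q^5 - q^7 + q^8 \]
be the $15$th cyclotomic polynomial.

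\begin{lem}\label{lem:Det}
For $(x,y) = (1, \ze - 1)$ one has
\[ \det(1 - qu) = \Phi(q), \qquad \det(1 - q\,u r_x r_y) = (1+q)(1+q^7). \]
Consequently, for $0 < \al < 1/2$, the number $F(e^{2\pi i\al})$ is finite and positive exactly when $\al$ lies in
\[ I \coloneqq \left(0, \tfrac{1}{15}\right) \cup \left(\tfrac{1}{14}, \tfrac{2}{15}\right) \cup \left(\tfrac{3}{14}, \tfrac{4}{15}\right) \cup \left(\tfrac{5}{14}, \tfrac{7}{15}\right). \]
\end{lem}

\begin{proof}
The first formula is clear. For the second, use the notation from the proof of Lemma \ref{lem:Form}. The rational function $\beta_0 \coloneqq \beta(1,1)$ has Taylor series $\sum_{j \ge 0} \lam_j q^j$, and $\Phi\beta_0$ is a polynomial of degree at most seven. Multiplying out the first eight terms gives
\[ \Phi\beta_0 = 2 - q - q^2 + q^3 - q^4 + q^5 + q^6 - q^7. \]
Hence $\mu \coloneqq (q-1)\beta_0 + 2$ equals $q(1+q^7)/\Phi(q)$. From $\beta(1,\ze) = (\beta_0 - 2)/q$ and $\beta(\ze, 1) = 1 + q\beta_0$ one finds
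\[ J(p_0) = \begin{pmatrix} \beta_0 - 1 & -\mu/q \\ \mu & (1-q)\mu/q \end{pmatrix}, \qquad F(q) = \det J(p_0) = \frac{(1+q)\mu}{q}, \]
which proves the second formula. The real function $F(e^{2\pi i\al})$ is positive at $\al = 0$. On $(0, 1/2)$ it has simple poles at $\frac{1}{15}, \frac{2}{15}, \frac{4}{15}, \frac{7}{15}$, simple zeros at $\frac{1}{14}, \frac{3}{14}, \frac{5}{14}$, and no other zeros or poles. This determines its sign.
\end{proof}

\begin{proof}[Proof of \Cref{thm:Main}]
Let $N = 72m$. By Proposition \ref{prop:E8} and Lemma \ref{lem:Det}, the hypotheses of \Cref{thm:Construction} hold. The resulting cocompact group $\Gam_m$ has a modular embedding. Since $v = r = 4$, its genus is zero, and its signature is
\[ (0; N/12, N/9, N/8, N) = (0; 6m, 8m, 9m, 72m). \]

The group $\Gam_m$ contains a rotation through $2\pi/N$, which has adjoint trace $1 + 2\cos(2\pi/N)$. By Corollary \ref{cor:Conjugates}, its adjoint trace field is $K \coloneqq \bbQ(\cos(2\pi/N))$. This field is a commensurability invariant \cite[Thm.\ 3.3.4 and Exer.\ 3.3.4]{MacR}, and it determines $N$ because $K(i)$ contains exactly $N$ roots of unity. So the groups $\Gam_m$ are pairwise incommensurable.

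The integer $k = 18m - 1$ is prime to $N$ and is not $\pm 1$ modulo $N$, and $k/N = 1/4 - 1/N$ lies in $(3/14, 4/15)$. By Corollary \ref{cor:Conjugates} and Lemma \ref{lem:Det}, the nontrivial embedding of $K$ induced by $q_0 \mapsto q_0^k$ gives an unbounded conjugate. Thus $\Gam_m$ is not arithmetic \cite{Takeuchi}.

Suppose now that $\Gam_m$ is commensurable with a triangle group. By Margulis's criterion \cite{Margulis}, the commensurator $\Del$ of $\Gam_m$ in $\PU(1,1)$ is a cocompact lattice. It contains a triangle group, so it is itself a triangle group \cite[\S 6]{Singerman}, say of signature $(0;a,b,c)$. Let $n = [\Del : \Gam_m]$, which is greater than $1$. Choose the notation so that the cone point of order $N$ lies over the cone point of order $c$. Then $N$ divides $c$, and $\cos(2\pi/c) \in K$ gives $\varphi(c) \le \varphi(N)$. As $N$ is even, $c = N$. Since $1/a + 1/b \le 5/6$, comparing Euler characteristics gives
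\begin{equation}\label{eq:Index}
n = \frac{2 - 30/N}{1 - 1/a - 1/b - 1/N} \le \frac{12(N - 15)}{N - 6} < 12.
\end{equation}
A point lying over the cone point of order $c$ has local degree $N$ if it is smooth, and local degree $e$ if it has order $N/e$. These local degrees add up to $n$. So $n$ is a sum of distinct elements of $\{1, 8, 9, 12\}$, one of which is $1$. It follows that $n \in \{9, 10\}$ and that the cone point of order $6m$ lies over one of the other two cone points. Hence $a$ or $b$ is at least $6$, and the equality in \eqref{eq:Index} gives
\[ n < \frac{2}{1 - 1/2 - 1/6 - 1/72} < 7. \]
This is a contradiction, so $\Gam_m$ is not commensurable with a triangle group.

It remains to find the quadrilateral. The involution
\[ \iota = (1a\ \,1b)(2b\ \,2c)(3a\ \,4a)(3b\ \,4c)(3c\ \,4b) \]
of the set of sides preserves lengths, commutes with $\ep \mapsto \ep^*$, and conjugates $s$ to $s^{-1}$. So $\iota(\ep, j) = (\iota\ep, j)$ is an involution of $S$ with $\iota s \iota = s^{-1}$ and $\iota t \iota = t$. The reflection $R$ of $\calT$ in the geodesic through the fixed points of $s$ and $t$ satisfies the same relations. Therefore $(R, \iota)$ induces an antiholomorphic involution of $Y^\circ = M \bs (\calT \times S)$. It covers an involution of $M \bs \calT$ that fixes both cusps, so it permutes the punctures given by $d$-cycles and preserves their lengths. These lengths are distinct, so the involution extends to an orientation-reversing isometry of $\calO$ that fixes all four cone points. Since $\calO$ is a sphere, the quotient is a geodesic quadrilateral with angles $\pi/6m$, $\pi/8m$, $\pi/9m$, and $\pi/72m$ in some order. Its reflection group contains $\Gam_m$ with index two.
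\end{proof}

\noindent\textbf{The modular embedding of $\Gam_m$}

\medskip

By Corollary \ref{cor:Conjugates} and Lemma \ref{lem:Det}, the unbounded conjugates of $\Gam_m$ are indexed by the integers $k$ prime to $72m$ with $k/72m \in I$. For example, the trace field of $\Gam_1$ has degree $12$, and the unbounded conjugates correspond to $k = 1, 7, 17, 19, 29, 31$. So this group of signature $(0;6,8,9,72)$ has a modular embedding $\bbB^1 \to (\bbB^1)^6$.

\begin{rem}\label{rem:Matrices}
The surface $Y$ retracts onto the graph whose vertices are the four triples and whose edges are the six pairs of partners. Take the edges at $T_2$ as a spanning tree and $(2b, 0)$ as base point. Multiplying the matrices $A(p)$ and $B$ along the three resulting loops and conjugating by $\mathrm{diag}(1,-1)$ shows that $\Gam_m$ is conjugate in $\PGL_2(\bbC)$ to the group generated by
\begin{gather*}
X_1 = \begin{pmatrix} q^9 & q^7 + q^2 + 1 \\ 0 & 1 \end{pmatrix}, \qquad X_2 = \begin{pmatrix} q^7 + q^5 + q^2 & 1 \\ q^5 + q^2 & 1 \end{pmatrix}, \\
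X_3 = \begin{pmatrix} -q^5 & q^5 \\ -q^5 - q^3 - q^2 - 1 & q^5 + q^3 + q^2 \end{pmatrix},
\end{gather*}
where $q = e^{2\pi i/72m}$. As a check, $X_3$, $X_1^{-1}X_2$, $X_1$, and $X_2X_3$ have eigenvalue ratios $q$, $q^8$, $q^9$, and $q^{12}$.
\end{rem}

\begin{rem}
The conjugate of $\Gam_m$ with $k = 36m - 1$ is bounded. So these groups, like Stover's, do not address the problem of finding new compact geodesic curves on Hilbert modular varieties \cite{McMullenTriangle, Stover}.
\end{rem}

Every $\Gam_m$ has coarea less than $4\pi$, which leaves the following open.

\begin{qtn}
Are there maximal cocompact nonarithmetic Fuchsian groups of arbitrarily large coarea that have a modular embedding?
\end{qtn}

\section{The proof of \Cref{thm:Ball}}\label{sec:Ball}

Two known results are needed. The first is due to Baldi and Ullmo \cite[Thm.\ 1.3.1]{BU}. If $n \ge 2$ and $\Lam < \PU(n,1)$ is a lattice, then $\Lam$ has a torsion-free subgroup $\Lam'$ of finite index, which can be taken normal, such that the adjoint local system $\mathfrak{sl}_{n+1}(\bbC)$ on $\Lam' \bs \bbB^n$ is a direct summand of $\wh{\bbV} \otimes \bbC$ for some polarizable integral variation of Hodge structure $\wh{\bbV}$.

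The second is due to Deligne \cite[1.12 and Prop.\ 1.13]{Deligne}. On a smooth connected complex algebraic variety, the complexification of the local system underlying a polarizable integral variation of Hodge structure is semisimple. Each irreducible summand underlies a polarizable complex variation of Hodge structure, which is unique up to a shift of the grading.

\begin{proof}[Proof of \Cref{thm:Ball}]
Let $\Lam \bs \bbB^n$ be the ambient orbifold. The immersion lifts to an identification of $\bbB^1$ with the disk of negative lines in a subspace $W \subset \bbC^{n+1}$ of signature $(1,1)$. Let $\Lam_W$ be the stabilizer of $W$ in $\Lam$. A modular embedding restricts to any subgroup of finite index, so one may assume that $\Gam$ is the full image of $\Lam_W$ in $\PU(W)$. Choose $\Lam'$ as above and let $C = (\Lam' \cap \Lam_W) \bs \bbB^1$. This is a smooth algebraic curve with a holomorphic map to $\Lam' \bs \bbB^n$.

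The subalgebra $\mathfrak{sl}(W) \subset \mathfrak{sl}_{n+1}(\bbC)$ defines a local subsystem of the pullback of $\wh{\bbV} \otimes \bbC$ to $C$. It is irreducible, since lattices are Zariski dense. Fix $\sig \in \Aut(\bbC)$ and let $E$ be its $\sig$-conjugate. Since $\wh{\bbV}$ is defined over $\bbZ$, the local system $E$ is also an irreducible summand of the pullback. By Deligne's theorem it carries a Hodge decomposition $E = \bigoplus E^j$, polarized by a flat hermitian form $h$.

The monodromy of $E$ preserves both $h$ and the Killing form, so its traces are real. This holds for every $\sig$, so the adjoint trace field, which is finitely generated and is a commensurability invariant, is a totally real number field. It follows that $\Gam^\sig$ is conjugate into one of the two real forms $\PU(2)$ and $\PGL_2(\bbR)$ of $\PGL_2(\bbC)$. Suppose that $\Gam^\sig$ is unbounded, and conjugate it into $\PGL_2(\bbR)$.

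The Lie bracket is an isomorphism of local systems $\bigwedge^2 E \to E$, so by uniqueness it shifts Hodge degrees by a constant. There is thus exactly one normalization of the grading with $[E^i, E^j] \subseteq E^{i+j}$. The grading is not trivial, since otherwise $h$ would be definite and $\Gam^\sig$ would be bounded. A nontrivial grading of $\mathfrak{sl}_2(\bbC)$ has the form $E^{-j} \oplus E^0 \oplus E^j$ with $j > 0$ and $E^j$ a line of nilpotent matrices. The line $E^j$ is the smallest nonzero step of the Hodge filtration, so it varies holomorphically. Taking its kernel gives a holomorphic map
\[ \phi^\sig : \bbB^1 \longrightarrow \bbP^1. \]
Each element of $\Lam_W$ normalizes $\Lam' \cap \Lam_W$, so it acts on $C$ and on the local system of Lie algebras $E$. By uniqueness it preserves the normalized grading. Hence $\phi^\sig$ intertwines the actions of $\Gam$ and $\Gam^\sig$.

By Schur's lemma, $h$ is a real multiple of the form $(X,X') \mapsto \Tr(X\conj{X'})$. A nonzero nilpotent matrix is isotropic for this form exactly when its kernel lies in $\bbP^1(\bbR)$. Since $h$ is definite on $E^j$, the map $\phi^\sig$ avoids $\bbP^1(\bbR)$, and so it takes values in one of the two complementary disks. By equivariance $\Gam^\sig$ preserves that disk. Identifying the disk with $\bbB^1$ completes the proof.
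\end{proof}

\end{document}
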